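\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the automorphism group of continuous spacetimes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the causal automorphisms of a spacetime of dimension at least three form a Lie group when the metric is merely continuous. No differentiability is required of the maps, and no causality condition is imposed. The same holds for continuous fields of convex cones without half-line factors. We also give sharp bounds for the dimensions of the causal and isometry groups.
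\end{abstract}
\maketitle

\section{Introduction.}

Lorentzian metrics that are only continuous appear in general relativity, for instance in the study of extensions across Cauchy horizons and singularities \cite{DL,Sb}. Their causality theory was developed by Chru\'sciel--Grant \cite{CG} and S\"amann \cite{Sa}, and for general fields of convex cones by Fathi--Siconolfi \cite{FS} and Minguzzi \cite{Mi}. It departs from the smooth theory in basic ways. There is no exponential map, and the light cone of a point can have non-empty interior, a phenomenon known as bubbling \cite{CG}.

The symmetries of a smooth spacetime of dimension at least three are understood in two steps. First, by the work of Hawking--King--McCarthy \cite{HKM} and Malament \cite{Ma}, a homeomorphism preserving the causal curves is a smooth conformal map. Second, conformal structures are of finite type, so their automorphisms form a Lie group \cite{Ko}; see \cite{FM} for the compact-open topology. The theorem of Myers--Steenrod \cite{MS} and its recent sub-Riemannian version \cite{SR} also begin by proving smoothness.

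For continuous metrics the first step is false. Calabi and Hartman \cite{CH} found non-differentiable isometries of continuous Riemannian metrics, and in Lorentzian signature isometries need not even be Lipschitz (Example \ref{ex:boost}). In the Riemannian case the Lie property survives, because the invariant distance makes the isometry group locally compact and one can apply \cite{RS}. A spacetime has no such distance. To our knowledge it has remained open whether the causal automorphisms of a continuous spacetime, or even its isometries, form a Lie group, or a locally compact group.

Our purpose is to answer this question. We call a group of homeomorphisms \emph{causal} if each of its elements takes timelike curves to causal curves. This covers the different notions of causal automorphism that bubbling forces one to distinguish. Precise definitions are in Section 2.

\begin{main}\label{thm:lie}
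Let $M$ be a connected manifold with a continuous field of proper cones $C$, none of which has a half-line factor. Then every closed causal subgroup of $\Homeo(M)$ is a Lie group in the compact-open topology. In particular, so is the group $\Aut(M,C)$ of homeomorphisms preserving the class of causal curves.
\end{main}

A Lorentz cone has no half-line factor exactly when its dimension is at least three. The hypothesis cannot be dropped (Example \ref{ex:factor}). For spacetimes we obtain the following.

\begin{maincor}\label{cor:spacetime}
Let $(M,g)$ be a continuous spacetime of dimension $n\geq 3$.
\begin{enumerate}
\item The causal automorphisms form a Lie group, and so do those that preserve the volume measure.
\item If $(M,g)$ is strongly causal, the bijections of $M$ preserving the chronological relation form a Lie group, and so do the bijections preserving the time separation.
\end{enumerate}
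\end{maincor}

An automorphism of a smooth spacetime is controlled by its $2$-jet at one point. The next result replaces this fact.

\begin{main}\label{thm:continuation}
Let $(M,C)$ be as in Theorem \ref{thm:lie} and let $G$ be a causal group. A sequence in $G$ that converges to the identity uniformly on some non-empty open set converges to the identity in $\Homeo(M)$. In particular, only the identity of $G$ fixes a non-empty open set pointwise.
\end{main}

Lastly, the classical bounds on the dimension remain valid.

\begin{main}\label{thm:dimension}
Let $G$ be a closed causal group of a continuous spacetime of dimension $n\geq3$. Then
\[
\dim G\leq \frac{(n+1)(n+2)}{2}.
\]
If $G$ preserves the volume measure, or if the spacetime is strongly causal and $G$ preserves the time separation, then $\dim G\leq n(n+1)/2$.
\end{main}

The two bounds are attained by the Einstein static universe and by Minkowski space, respectively.

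For constant cone fields, the linearity of order automorphisms is due to Alexandrov \cite{Al}, Zeeman \cite{Ze}, Rothaus \cite{Ro} and Noll--Sch\"affer \cite{NS}. As in that circle of ideas, we reduce the flat case to an additive functional equation. Excluding small subgroups by rescaling at the size of their displacement and comparing with a flat tangent space is the technique used for singular spaces in \cite{FY,CC,CN,GS}. In those papers equicontinuity and local compactness come for free from the distance. Here they have to be proved. We deduce them from the fact that every single element of small displacement is close to a translation at its own scale. Theorem \ref{thm:dimension} is a semicontinuity statement of the kind proved for domains in $\mathbb{C}^n$ in \cite{FMP}, and for non-collapsing Ricci limits by N\'u\~nez-Zimbr\'on, Santos-Rodr\'iguez and Zamora (see \cite{Za}).

Section 2 collects definitions and standard facts. Section 3 studies causal maps of small displacement. Theorems \ref{thm:lie} and \ref{thm:continuation} and Corollary \ref{cor:spacetime} are proved in Section 4, and Theorem \ref{thm:dimension} in Section 5. Section 6 contains two examples.

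\section{Preliminaries.}

Manifolds are smooth, connected, second countable and without boundary. All charts are taken onto $\R^n$, and $B(x,r)$ is the closed Euclidean ball in the chart at hand.

\subsection{Convex cones}
A cone $C\subset\R^n$ is \emph{proper} if it is closed and convex, has non-empty interior and contains no line. It has a \emph{half-line factor} if $C=[0,\infty)u+C'$, where $C'$ is a cone in a hyperplane that does not contain $u$.

A \emph{supporting functional} at $v\in\partial C\setminus\{0\}$ is a linear functional $\ell$ of norm one with $\ell\geq0$ on $C$ and $\ell(v)=0$. If it is unique, we call both $v$ and $\ell$ \emph{regular}. The cone $C$ is the intersection of the half-spaces $\{\ell\geq0\}$ with $\ell$ regular \cite[Section 2.2]{Sc}. At a regular point the tangent cone of $C$ is a half-space, and hence
\begin{equation}\label{eq:regular}
w_t\to w\ \text{ and }\ \ell(w)>0\quad\Longrightarrow\quad w_t+tv\in\inte C\ \text{ for all large } t.
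\end{equation}

\begin{lem}\label{lem:span}
Suppose that $C$ has no half-line factor, and let $\ell_0$ be regular. Then the regular functionals other than $\ell_0$ span $(\R^n)^*$.
\end{lem}

\begin{proof}
The regular functionals span, since $C$ contains no line. If those different from $\ell_0$ did not, they would all vanish on a vector $u$ with $\ell_0(u)=1$. Then $C=[0,\infty)u+(C\cap\ker\ell_0)$.
\end{proof}

\begin{lem}\label{lem:halfspace}
Suppose that $C$ has no half-line factor, and let $\nu\neq0$ be a linear functional. If a vector $e$ satisfies $u\pm e\in C$ for all $u\in\inte C$ with $|\nu(u)|\geq4$, then $e=0$.
\end{lem}

\begin{proof}
Let $v\in\partial C$ with $\nu(v)\neq0$, rescaled so that $|\nu(v)|>4$. Then $v\pm e\in C$, so every supporting functional at $v$ vanishes on $e$.

Now let $\ell$ be the functional of a regular point $v$, and assume that it is not proportional to $\nu$. Then $v$ is a limit of boundary points $v_j$ with $\nu(v_j)\neq0$; otherwise $\partial C$ would lie in $\ker\nu$ near $v$, and $\ker\nu$ would support $C$ at $v$. Supporting functionals at $v_j$ converge to $\ell$, so $\ell(e)=0$. At most one regular functional is proportional to $\nu$, and Lemma \ref{lem:span} gives $e=0$.
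\end{proof}

\subsection{Cone fields and causal curves}
A \emph{continuous field of proper cones} assigns a proper cone $C_x\subset T_xM$ to each point, so that in charts $C_x\cap B(0,1)$ is continuous in the Hausdorff distance. Thus every compact subset of $\inte C_p$ lies in $\inte C_x$ for $x$ near $p$. Similarly, every closed convex cone whose interior contains $C_p\setminus\{0\}$ contains $C_x$ for $x$ near $p$.

\begin{defi}
A curve is \emph{timelike} if it is piecewise $C^1$ and its one-sided derivatives lie in the interiors of the cones. A continuous curve $\gamma$ is \emph{causal} if
\[
\gamma(t)-\gamma(s)\in K
\]
whenever $s\leq t$, the arc $\gamma([s,t])$ lies in an open subset $U$ of a chart, and $K$ is a closed convex cone containing $C_x$ for all $x\in U$.
\end{defi}

Up to monotone reparametrization, the causal curves are the usual ones: locally Lipschitz curves with $\gamma'\in C_\gamma$ almost everywhere. With the above formulation it is clear that uniform limits of causal curves are causal.

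We will use repeatedly the following consequence of the definitions. If a sequence of causal curves lies in neighbourhoods shrinking to $p$, then any limit of positive multiples of their chords belongs to $C_p$. The next lemma allows us to keep curves in such neighbourhoods without a causality condition.

\begin{lem}\label{lem:confine}
Let $U=\{|x|<R\}$ in a chart, and let $K$ be a closed convex cone containing $C_x$ for all $x\in U$. Let $\theta$ be a linear functional with $\theta(v)\geq|v|$ on $K$, and suppose that $R':=(1+2|\theta|)\rho<R$. Let $\gamma_s$, $s\in[0,1]$, be a continuous family of causal curves in $M$ with endpoints in $B(0,\rho)$. If $\gamma_0$ lies in $U$, then every $\gamma_s$ lies in $B(0,R')$.
\end{lem}

\begin{proof}
A causal curve $\gamma$ in $U$ from $a$ to $b$ satisfies
\begin{equation}\label{eq:diamond}
|\gamma(t)-a|\leq\theta(\gamma(t)-a)\leq\theta(b-a).
\end{equation}
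So $\gamma_s$ lies in $U$ if and only if it lies in $B(0,R')$. The first condition on $s$ is open and the second is closed.
\end{proof}

A \emph{continuous spacetime} $(M,g)$ is a manifold with a continuous, time-oriented Lorentzian metric, and $C_x$ is its closed future cone. We write $x\ll y$ if a timelike curve runs from $x$ to $y$; this relation is open. The \emph{time separation} $\tau(x,y)$ is the supremum of the lengths of these curves, and is zero if there are none. Perturbing the ends of a timelike curve shows that $\tau$ is lower semicontinuous. The spacetime is \emph{strongly causal} if each point has arbitrarily small open neighbourhoods $W$ that contain every timelike curve with endpoints in $W$.

\subsection{Groups of homeomorphisms}
With the compact-open topology, $\Homeo(M)$ is a Polish group \cite{Ar}. It is therefore complete in its two-sided uniformity \cite[Section 1.2]{BK}: a sequence $f_k$ converges provided that $f_kf_l^{-1}\to\Id$ and $f_k^{-1}f_l\to\Id$ as $k,l\to\infty$.

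A subgroup is \emph{causal} if all its elements map timelike curves to causal curves. The closure of a causal group is causal. The group $\Aut(M,C)$ of \emph{causal automorphisms} consists of the homeomorphisms $f$ such that $f$ and $f^{-1}$ map causal curves to causal curves. It is closed and causal.

\begin{thm}[Gleason--Yamabe \cite{MZ}]\label{thm:GY}
A locally compact Hausdorff group is a Lie group if some neighbourhood of the identity contains no non-trivial subgroup.
\end{thm}

\begin{thm}[Borsuk {\cite[Section 4]{De}}]\label{thm:borsuk}
Let $U$ be a bounded, open, symmetric neighbourhood of the origin in $\R^m$. If $k<m$, every continuous odd map $\partial U\to\R^k$ has a zero.
\end{thm}

In a chart we define the \emph{displacement} of a homeomorphism $f$ by
\[
\Delta_f(x):=f(x)-x,\qquad \|f\|_S:=\sup_{x\in S}|\Delta_f(x)|,
\]
with $\|f\|_S=\infty$ if $f(S)$ leaves the chart. Brouwer's fixed point theorem, applied to $z\mapsto y-\Delta_f(z)$, shows that
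\begin{equation}\label{eq:brouwer}
\|f\|_{B(x,r)}\leq\eps<r\ \Longrightarrow\ B(x,r-\eps)\subset f(B(x,r))\ \text{ and }\ \|f^{-1}\|_{B(x,r-\eps)}\leq\eps.
\end{equation}

\section{Causal maps of small displacement.}

In this section and the next, $(M,C)$ is as in Theorem \ref{thm:lie} and $G$ is a causal group. Rescaled elements of $G$ are not known to be equicontinuous, so their limits are a priori only relations. We begin with a rigidity statement for such relations.

\begin{prop}\label{prop:flat}
Let $C\subset\R^n$ be a proper cone with no half-line factor, and let $\Gamma\subset\R^n\times\R^n$ satisfy:
\begin{enumerate}
\item every $x\in\R^n$ belongs to some pair $(x,x')\in\Gamma$, and $|x'-x|\leq1$ for all such pairs;
\item for $(x,x'),(y,y')\in\Gamma$,
\[
y-x\in\inte C\Rightarrow y'-x'\in C,\qquad y'-x'\in\inte C\Rightarrow y-x\in C.
\]
\end{enumerate}
Then $x'-x$ is constant on $\Gamma$.
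\end{prop}

\begin{proof}
Let $\ell$ be the functional of a regular point $v$. We claim that for $(x,x'),(y,y')\in\Gamma$,
\begin{equation}\label{eq:monotone}
\ell(x)<\ell(y)\quad\Longrightarrow\quad\ell(x')\leq\ell(y').
\end{equation}
Choose $z$ with $\ell(x)<\ell(z)<\ell(y)$. Put $z_t=z+tv$, and take $(z_t,z_t+e_t)\in\Gamma$. Along some sequence $t\to\infty$ the vectors $e_t$ converge to a vector $e$. By \eqref{eq:regular}, $z_t-x\in\inte C$ for large $t$. Hence $z_t+e_t-x'\in C$, and $\ell(x')\leq\ell(z+e)$. On the other hand $z_t-y\notin C$, so $z_t+e_t-y'\notin\inte C$. By \eqref{eq:regular} again, $\ell(z+e)\leq\ell(y')$. This proves the claim.

Define
\[
\varphi_\ell(s):=\sup\{\,\ell(x')\mid (x,x')\in\Gamma,\ \ell(x)<s\,\}.
\]
This function is non-decreasing and $|\varphi_\ell(s)-s|\leq1$. By \eqref{eq:monotone}, every $(y,y')\in\Gamma$ satisfies $\varphi_\ell(\ell(y))\leq\ell(y')\leq\varphi_\ell(s)$ for all $s>\ell(y)$. Thus $\ell(y')=\varphi_\ell(\ell(y))$ whenever $\varphi_\ell$ is continuous at $\ell(y)$.

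By Lemma \ref{lem:span} we can write $\ell=\sum_{i=1}^rc_i\ell_i$, with the $\ell_i$ regular, linearly independent and different from $\ell$, and with all $c_i\neq0$. Distinct regular functionals are not proportional, so $r\geq2$. Monotone functions have countably many discontinuities, and therefore
\[
\varphi_\ell\Big(\sum_{i=1}^rc_is_i\Big)=\sum_{i=1}^rc_i\,\varphi_{\ell_i}(s_i)\qquad\text{for almost every } s\in\R^r.
\]
Applying $\partial_{s_1}\partial_{s_2}$ in the sense of distributions gives $\varphi_\ell''=0$. Being monotone, $\varphi_\ell$ is affine everywhere, and its slope is one because $\varphi_\ell(s)-s$ is bounded. Hence $\ell(x'-x)$ is constant on $\Gamma$. Since the regular functionals span, we are done.
\end{proof}

\begin{prop}\label{prop:translation}
Let $\Omega$ be a compact subset of a chart and let $0<\eta<1$. There are $\Lambda\geq1/\eta$ and $\eps_0>0$ with the following property. If $f\in G$, $x\in\Omega$, $0<\eps\leq\eps_0$ and $\|f\|_{B(x,\Lambda\eps)}\leq\eps$, then
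\[
|\Delta_f(y)-\Delta_f(x)|\leq\eta\eps\qquad\text{for all } y\in B(x,\eps/\eta).
\]
\end{prop}

\begin{proof}
Otherwise, for every large $k$ there is a counterexample $f_k,x_k,y_k,\eps_k$ with $\Lambda=k$ and $\eps_k\leq k^{-2}$. We may assume that $x_k\to p$. The maps
\[
F_k(z):=\frac{f_k(x_k+\eps_kz)-x_k}{\eps_k},\qquad z\in B(0,k),
\]
move points by at most one. After passing to a subsequence, their graphs converge in the Kuratowski sense to a set $\Gamma$, which satisfies condition (1) of Proposition \ref{prop:flat}.

We check (2) for the cone $C_p$. Let $(z,z')$ and $(w,w')$ be limits of $(z_k,F_k(z_k))$ and $(w_k,F_k(w_k))$. If $w-z\in\inte C_p$, then for large $k$ the segment from $x_k+\eps_kz_k$ to $x_k+\eps_kw_k$ is timelike. Its image under $f_k$ is a causal curve in $B(x_k,(k+1)\eps_k)$. These balls shrink to $p$, so $w'-z'\in C_p$. The other implication follows in the same way from $f_k^{-1}\in G$, whose displacement is controlled by \eqref{eq:brouwer}.

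Hence $z'-z$ is constant on $\Gamma$. But the points $x_k$ and $y_k$ produce in the limit two pairs of $\Gamma$ whose displacements differ by at least $\eta$.
\end{proof}

For the next two lemmas we fix a compact set $\Omega$ in a chart, and let $\Lambda\geq6$ and $\eps_0$ be the constants for $\eta=1/6$. We assume that
\begin{equation}\label{eq:standing}
B(x,r)\subset\Omega,\qquad 0<\eps\leq\eps_0,\qquad 6\Lambda\eps\leq r.
\end{equation}

\begin{lem}\label{lem:powers}
If $f\in G$ and $\|f^i\|_{B(x,r)}\leq\eps$ for $1\leq i\leq2^m$, then $\|f\|_{B(x,r/2)}\leq(2/3)^m\eps$.
\end{lem}

\begin{proof}
Suppose that $h$ and $h^2$ have displacement at most $\delta\leq\eps$ on $B(x,\rho)$, where $\rho\leq r$. For $y\in B(x,\rho-\Lambda\delta)$, Proposition \ref{prop:translation} gives
\[
2|\Delta_h(y)|\leq|\Delta_{h^2}(y)|+|\Delta_h(h(y))-\Delta_h(y)|\leq\delta+\delta/6.
\]
So $\|h\|_{B(x,\rho-\Lambda\delta)}\leq2\delta/3$. By induction on $a$, the powers $f^i$ with $i\leq2^{m-a}$ have displacement at most $(2/3)^a\eps$ on the ball of radius $r-\Lambda\eps\sum_{b<a}(2/3)^b$. This radius is at least $r-3\Lambda\eps\geq r/2$.
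\end{proof}

\begin{lem}\label{lem:cauchy}
Every sequence in $\mathcal U:=\{f\in G\mid\|f\|_{B(x,r)}\leq\eps\}$ has a subsequence such that $\|f_kf_l^{-1}\|_{B(x,r/2)}\to0$ as $k,l\to\infty$.
\end{lem}

\begin{proof}
Let $\delta\leq\eps$ and $\rho\leq r$. Suppose that $\mathcal A\subset G$ and $f_0\in G$ satisfy $\|ff_0^{-1}\|_{B(x,\rho)}\leq\delta$ for all $f\in\mathcal A$. Choose a finite $\delta$-dense subset $S$ of $B(x,\rho-\Lambda\delta)$. Split $\mathcal A$ into finitely many pieces, on each of which the values of $ff_0^{-1}$ at each point of $S$ vary by at most $\delta/6$.

Take $f_1,f_2$ in one piece, and put $h_i=f_if_0^{-1}$. By Proposition \ref{prop:translation}, $|h_1-h_2|\leq\delta/2$ on $B(x,\rho-\Lambda\delta)$. Since $f_1f_2^{-1}=h_1h_2^{-1}$, we get from \eqref{eq:brouwer} that
\[
\|f_1f_2^{-1}\|_{B(x,\rho-(\Lambda+1)\delta)}\leq\delta/2.
\]
So the step can be repeated on each piece with $\delta/2$ in place of $\delta$, and with any of its elements as $f_0$.

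Start with $\mathcal A=\mathcal U$, $f_0=\Id$, $\delta=\eps$ and $\rho=r$. The total loss of radius is at most $2(\Lambda+1)\eps\leq r/2$. Thus, for each $m\geq1$, $\mathcal U$ is a finite union of sets in which $\|f_1f_2^{-1}\|_{B(x,r/2)}\leq2^{-m}\eps$. A diagonal argument finishes the proof.
\end{proof}

\section{The automorphism group of a continuous cone field.}

The previous section gives information on a single ball. Theorem \ref{thm:continuation} spreads it to the whole manifold, so we prove it first.

\begin{proof}[Proof of Theorem \ref{thm:continuation}]
Let $h_k$ be the given sequence. Let $Z$ be the open set of points having a neighbourhood on which $h_k\to\Id$ uniformly. We must show that $Z=M$. Denote by $\mathcal S$ the set of all sequences in $G$ that converge to the identity locally uniformly on $Z$. It is closed under products, and by \eqref{eq:brouwer} under inverses.

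Suppose that $Z\neq M$. In a chart around a point of $\partial Z$ we can find an open ball contained in $Z$ whose boundary contains a point $p\notin Z$. Put the origin at $p$, and let $\nu$ be the linear functional given by the outer unit normal of this ball at $p$. For each $j$ and all sufficiently small $r$, the compact set
\[
H_{j,r}:=\{\,x\mid |x|\leq jr,\ \nu(x)\leq-r\,\}
\]
lies in $Z$.

\smallskip
\noindent\emph{Claim. For each $\eta\in(0,1)$ there are arbitrarily small $r>0$ such that}
\[
\limsup_{k\to\infty}\|f_k\|_{B(0,r)}\leq\eta r\qquad\text{for all }(f_k)\in\mathcal S.
\]

If the claim fails, we can choose radii $r_j\to0$ and elements $f_j\in G$ such that $\|f_j\|_{B(0,r_j)}>\eta r_j$, while $f_j$ and $f_j^{-1}$ have displacement at most $r_j/j$ on $H_{j,r_j}$. Dilate the chart by $1/r_j$. Then $\|f_j\|_{B(0,1)}>\eta$, and $f_j^{\pm1}$ have displacement at most $1/j$ on
\[
H_j:=\{\,x\mid |x|\leq j,\ \nu(x)\leq-1\,\}.
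\]
The cone fields converge to $C_p$ uniformly on bounded sets.

Let $z_0$ satisfy $|z_0|=2$ and $\nu(z_0)=-2$. Move along the segment from $z_0$ to a point of $B(0,1)$ displaced by more than $\eta$, and stop at the first point whose displacement equals $\eta$. This gives a path $z_j(s)$ in $B(0,2)$, $s\in[0,1]$, whose image $w_j(s):=f_j(z_j(s))$ lies in $B(0,3)$. Along a subsequence, $w_j(1)-z_j(1)$ converges to a vector $e$ with $|e|=\eta$.

Fix $u\in\inte C_p$ with $|\nu(u)|\geq4$, and choose $u'=\pm u$ so that $\nu(u')\leq-4$. Consider the two families of segments
\[
\sigma_s=[z_j(s),\,z_j(s)+u'],\qquad \sigma'_s=[w_j(s),\,w_j(s)+u'].
\]
For large $j$ they are timelike when run in the direction of $u$. Their endpoints $z_j(s)+u'$ and $w_j(s)+u'$ lie in $H_j$, and so do the whole segments $\sigma_0$ and $\sigma_0'$. Hence the causal curves $f_j(\sigma_s)$ and $f_j^{-1}(\sigma'_s)$ have their endpoints in $B(0,4+|u|)$, and lie entirely in this ball when $s=0$. By Lemma \ref{lem:confine}, all of them lie in a ball whose radius does not depend on $j$.

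For $s=1$ we have
\[
f_j(z_j(1)+u')-w_j(1)\to u'-e,\qquad f_j^{-1}(w_j(1)+u')-z_j(1)\to u'+e.
\]
These limits belong to $C_p$ if $u'=u$, and to $-C_p$ if $u'=-u$. In both cases $u\pm e\in C_p$. Lemma \ref{lem:halfspace} now gives $e=0$, and this contradiction proves the claim.

\smallskip
Take the constants $\Lambda,\eps_0$ of \eqref{eq:standing} for a ball $\Omega$ around $p$, in the original chart. Apply the claim with $\eta=1/(12\Lambda)$, and with $r$ so small that \eqref{eq:standing} holds for $\eps=2\eta r$. Every fixed power $(h_k^i)_k$ belongs to $\mathcal S$. So, given $m$, for large $k$ we have $\|h_k^i\|_{B(0,r)}\leq\eps$ for all $1\leq i\leq2^m$. Lemma \ref{lem:powers} yields $\|h_k\|_{B(0,r/2)}\leq(2/3)^m\eps$. As $m$ is arbitrary, $p\in Z$, a contradiction.

The last assertion of the theorem is the case of a constant sequence.
\end{proof}

We can now show that closed causal groups are Lie groups.

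\begin{proof}[Proof of Theorem \ref{thm:lie}]
Let $G$ be closed and causal. Choose $x,r,\eps$ as in \eqref{eq:standing}, and let $\mathcal U$ be the set in Lemma \ref{lem:cauchy}. Then $\mathcal V:=\mathcal U\cap\mathcal U^{-1}$ is a neighbourhood of the identity in $G$.

Given a sequence in $\mathcal V$, apply Lemma \ref{lem:cauchy} to it and to the sequence of its inverses. We obtain a subsequence for which $f_kf_l^{-1}$ and $f_k^{-1}f_l$ converge to the identity uniformly on $B(x,r/2)$ as $k,l\to\infty$. By Theorem \ref{thm:continuation}, they converge to the identity in $\Homeo(M)$. So $f_k$ converges in $\Homeo(M)$, and its limit lies in $G$. Since $G$ is metrizable, $\mathcal V$ has compact closure, and $G$ is locally compact.

If $f$ belongs to a subgroup contained in $\mathcal V$, then Lemma \ref{lem:powers} applies for every $m$. Thus $f$ fixes $B(x,r/2)$ pointwise, and $f=\Id$ by Theorem \ref{thm:continuation}. Theorem \ref{thm:GY} concludes the proof.
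\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spacetime}]
A cone with a half-line factor has a face of codimension one, and a Lorentz cone of dimension $n\geq3$ has none. The homeomorphisms preserving a Radon measure form a closed subgroup of $\Homeo(M)$. So (1) follows from Theorem \ref{thm:lie}.

For (2), strong causality implies that the sets $\{z\mid a\ll z\ll b\}$ form a basis of the topology. Therefore a bijection $f$ with $x\ll y\Leftrightarrow f(x)\ll f(y)$ is a homeomorphism.

We check that $f$ maps a timelike curve $\gamma$ to a causal curve. Let $f\gamma([s,t])\subset U$, with $U$ and $K$ as in the definition. Subdivide $[s,t]$ so finely that consecutive points of $f\gamma$ lie in a set $W\subset U$ provided by strong causality. They are joined by a timelike curve, which stays in $W$, so their difference lies in $K$. Adding up, $f\gamma(t)-f\gamma(s)\in K$.

The group of these bijections is closed. Indeed, let $f_k\to f$ and $x\ll y$. Since $\ll$ is open, $f_k^{-1}f(x)\ll f_k^{-1}f(y)$ for large $k$, and so $f(x)\ll f(y)$. The same holds for $f^{-1}$.

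Finally, $\tau(x,y)>0$ exactly when $x\ll y$, so the bijections preserving $\tau$ form a subgroup. If $f$ is a limit of such maps, lower semicontinuity gives $\tau(f(x),f(y))\leq\tau(x,y)$, and likewise for $f^{-1}$. Hence this subgroup is closed too.
\end{proof}

\section{Upper bounds on the dimension.}

Let $(M,g)$ and $G$ be as in Theorem \ref{thm:dimension}. Write $\langle\cdot,\cdot\rangle$ for the Minkowski product of signature $(-,+,\dots,+)$ on $\R^n$, with time coordinate $x^0$ and unit time vector $e_0$. The word \emph{null} will always refer to this product.

We use the infinitesimal form of Liouville's theorem (see \cite{Ko}). For $n\geq3$, a smooth vector field $\xi$ on a ball with $\langle D\xi\,v,v\rangle=0$ for all null $v$ is the restriction of a conformal Killing field of Minkowski space. These fields are polynomial and form a space of dimension $(n+1)(n+2)/2$. They satisfy $\partial_0\xi^0=\frac1n\operatorname{div}\xi$, and those with zero divergence are the Killing fields, a space of dimension $n(n+1)/2$. Let $V$ be the space of Killing fields if $G$ satisfies one of the two additional hypotheses of Theorem \ref{thm:dimension}. Otherwise let $V$ be the space of conformal Killing fields. We have to prove that $\dim G\leq\dim V$.

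Fix a chart centred at a point $p$, in which $g(p)$ is the Minkowski product and $e_0$ is future directed. Fix also radii $r_j\to0$. Whenever the index $j$ appears, we work in this chart dilated by $1/r_j$, with the metric rescaled accordingly, and we write $B_s=B(0,s)$. Choose positive numbers $\omega_j\to0$ that bound the difference between $g$ and the Minkowski product on $B_{20}$, and set
\[
\eps_j:=\sqrt{\omega_j}.
\]
Thus $\eps_j$ is small, but much larger than the error in the metric. The letter $A$ denotes constants independent of $j$, and $j$ is always large. Lemma \ref{lem:confine} applies with $\theta=3x^0$, $\rho=2$, $R'=14$ and $R=20$.

For a null vector $v$ with $0<|v|\leq4$, put $v^+=v\pm A_0\omega_je_0$, with the sign of $v^0$. If the constant $A_0$ is large enough, segments in $B_{20}$ with direction $v^+$ are timelike, up to orientation. The cones on $B_{20}$ lie in a round cone whose aperture exceeds that of the Minkowski cone by $O(\omega_j)$. So, if $f\in G$ maps the segment $[x,x+v^+]\subset B_{14}$ into $B_{14}$, then $\langle v,f(x+v^+)-f(x)\rangle\leq A\omega_j$. Since $\langle v,v^+\rangle=O(\omega_j)$, this gives
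\begin{equation}\label{eq:null}
\langle v,\Delta_f(x+v^+)-\Delta_f(x)\rangle\leq A\omega_j.
\end{equation}

\begin{prop}\label{prop:linear}
There is $c>0$ with the following property. If $f_j\in G$ and $\|f_j\|_{B_1}\leq\eps_j$, then every subsequence of $\xi_j:=\Delta_{f_j}/\eps_j$ has a further subsequence converging uniformly on $B_{1+c}$ to an element of $V$.
\end{prop}

\begin{proof}
We write $f=f_j$ and divide the argument into four steps.

\smallskip
\noindent\emph{Step 1. There is $c\in(0,1/4)$, independent of the sequence, such that $\|f\|_{B_{1+4c}}\leq A\eps_j$.}

By compactness it suffices to find a neighbourhood of each $z_0\in B_1$ on which this bound holds. The null vectors $v\neq0$ with $z_0+v\in\inte B_1$ form a non-empty open subset of the null cone. As $n\geq3$, they include a basis $v_1,\dots,v_n$. Choose $b\in(0,1/2)$ with $B(z_0+v_i,4b)\subset B_1$ for all $i$, and a point $z_*\in B(z_0,b)\cap\inte B_1$.

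Given a point of $B(z_0,b)$, let $z(s)$, $s\in[0,1]$, run along the segment from $z_*$ to it, stopping early if $|\Delta_f|$ reaches $b$. Put $w(s)=f(z(s))$. The points $z(s)+v_i^+$ and $w(s)+v_i^+$ lie in $B(z_0+v_i,3b)$, where $f^{\pm1}$ have displacement at most $\eps_j$. For $s=0$, the segments $[z(s),z(s)+v_i^+]$ and $[w(s),w(s)+v_i^+]$ lie in a fixed compact subset of $\inte B_1$. By Lemma \ref{lem:confine}, their images under $f$ and $f^{-1}$, respectively, lie in $B_{14}$ for all $s$.

Let $e=w(1)-z(1)$. Applying \eqref{eq:null} to $f$ at $z(1)$ and to $f^{-1}$ at $w(1)$, we get $|\langle v_i,e\rangle|\leq A\eps_j$ for all $i$. Hence $|e|\leq A\eps_j<b$. So the path did not stop early, and the bound holds on $B(z_0,b)$.

\smallskip
\noindent\emph{Step 2. Uniformly over $x,y\in B_{1+3c}$ with $v=y-x$ null,}
\begin{equation}\label{eq:approx}
\langle v,\xi_j(y)-\xi_j(x)\rangle\to0.
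\end{equation}

Let $y_1=x+v^+$ and $y_2=f^{-1}(f(x)+v^+)$. By Step 1 and \eqref{eq:brouwer}, we may apply \eqref{eq:null} to $f$ at $x$ and to $f^{-1}$ at $f(x)$. This gives
\[
\langle v,\Delta_f(y_1)-\Delta_f(x)\rangle\leq A\omega_j,\qquad \langle v,\Delta_f(y_2)-\Delta_f(x)\rangle\geq-A\omega_j.
\]
Both $y_1$ and $y_2$ are within $A\eps_j$ of $y$. Apply Proposition \ref{prop:translation} in the undilated chart, with $\eps=A\eps_jr_j$ and arbitrarily small $\eta$. It shows that $\Delta_f(y_i)-\Delta_f(y)=o(\eps_j)$, uniformly. Since $\omega_j=o(\eps_j)$, \eqref{eq:approx} follows.

\smallskip
\noindent\emph{Step 3. Subsequences converge to conformal Killing fields.}

Let $\mu$ be the surface measure on the part of the future null cone with $|v|\leq c$. The linear map $Qy=\int\langle v,y\rangle v\,d\mu(v)$ is invertible, because these vectors span $\R^n$. By \eqref{eq:approx}, uniformly on $B_{1+2c}$,
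\[
\xi_j(x)=Q^{-1}\int\langle v,\xi_j(x+v)\rangle\,v\,d\mu(v)+o(1).
\]
We substitute this formula into itself. The map $(v,v')\mapsto v+v'$ is a submersion at non-parallel pairs of null vectors, and these pairs have full measure as $n\geq3$. So $\mu*\mu$ is absolutely continuous, and uniformly on $B_{1+c}$,
\[
\xi_j(x)=\int k(y)\,\xi_j(x+y)\,dy+o(1).
\]
Here $k$ is a fixed integrable matrix-valued function supported in $B_{2c}$. Since the $\xi_j$ are bounded and translations are continuous in $L^1$, the integrals form an equicontinuous family. Hence a subsequence of $\xi_j$ converges uniformly on $B_{1+c}$ to a continuous field $\xi$.

The limit satisfies $\langle v,\xi(x+v)-\xi(x)\rangle=0$ for null $v$, and so do its mollifications on smaller balls. Differentiating, we see that these are conformal Killing fields. Such fields form a finite-dimensional space, so $\xi$ is one as well.

\smallskip
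\noindent\emph{Step 4. Under either additional hypothesis, $\xi$ is a Killing field.}

Suppose that $G$ preserves the volume. Its density $\varrho_j$ tends to one uniformly on $B_{20}$. Let $\phi$ be smooth and compactly supported in $\inte B_1$. By \eqref{eq:brouwer}, $\phi\circ f$ is also supported in $B_1$, and
\[
0=\frac1{\eps_j}\int(\phi\circ f-\phi)\,\varrho_j\,dx\longrightarrow\int d\phi(\xi)\,dx.
\]
Thus $\operatorname{div}\xi=0$.

Suppose instead that $M$ is strongly causal and $G$ preserves $\tau$. By strong causality and \eqref{eq:diamond}, every timelike curve with endpoints in $B_2$ stays in $B_{14}$. Its length is then at most $1+A\omega_j$ times the increment of $x^0$. For $x$ and $y=x+te_0$ in $B_1$, with $t>0$, we get
\[
(1-A\omega_j)\,t\leq\tau(x,y)=\tau(f(x),f(y))\leq(1+A\omega_j)\big(t+\eps_j(\xi_j^0(y)-\xi_j^0(x))\big).
\]
Hence $\xi^0(y)\geq\xi^0(x)$. The fields $\Delta_{f_j^{-1}}/\eps_j$ converge to $-\xi$ on $B_1$, and the same argument gives the opposite inequality. So $\partial_0\xi^0=0$, and again $\operatorname{div}\xi=0$.
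\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
By Theorem \ref{thm:lie}, $G$ is a Lie group; let $\mathfrak g$ be its Lie algebra. Suppose that $\dim\mathfrak g>\dim V$. The set
\[
U_j:=\{\,X\in\mathfrak g\mid\|\exp(tX)\|_{B_1}<\eps_j\ \text{ for all }|t|\leq1\,\}
\]
is an open, symmetric, star-shaped neighbourhood of the origin. It is also bounded. Otherwise some $X\neq0$ would satisfy $\|\exp(tX)\|_{B_1}\leq\eps_j$ for all $t\in\R$. By Lemma \ref{lem:powers} every $\exp(tX)$ would fix $B_{1/2}$ pointwise, contradicting Theorem \ref{thm:continuation}.

Let $P$ be the orthogonal projection of $L^2(B_1,\R^n)$ onto $V$. The map
\[
X\longmapsto P\big(\Delta_{\exp X}-\Delta_{\exp(-X)}\big)
\]
is continuous and odd on $\partial U_j$. By Theorem \ref{thm:borsuk} it vanishes at some $X_j\in\partial U_j$. As $X_j$ is a boundary point,
\begin{equation}\label{eq:boundary}
\max_{|t|\leq1}\|\exp(tX_j)\|_{B_1}=\eps_j.
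\end{equation}

Fix a non-principal ultrafilter on $\mathbb N$. For a sequence $\mathbf t=(t_j)$ in $[-1,1]$, Proposition \ref{prop:linear} shows that
\[
\Xi(\mathbf t):=\lim_j\ \eps_j^{-1}\Delta_{\exp(t_jX_j)}
\]
exists along the ultrafilter, uniformly on $B_{1+c}$, and belongs to $V$. Its supremum norm on $B_1$ is at most one. By \eqref{eq:boundary}, this norm equals one for some sequence $\mathbf t^*$. From $\Delta_{fh}=\Delta_f\circ h+\Delta_h$ we obtain
\[
\Xi(\mathbf s+\mathbf t)=\Xi(\mathbf s)+\Xi(\mathbf t)
\]
whenever the three sequences take values in $[-1,1]$.

The choice of $X_j$ gives $\Xi(1)=\Xi(-1)$, while additivity gives $\Xi(1)=-\Xi(-1)$. So $\Xi(\pm1)=0$, and then $\Xi(\pm1/2)=0$. Write $t_j^*=a_j+s_j$ with $a_j=\pm1/2$ and $|s_j|\leq1/2$. The sign of $a_j$ is constant along the ultrafilter, so
\[
\Xi(\mathbf t^*)=\Xi(\mathbf s)=\tfrac12\,\Xi(2\mathbf s).
\]
The left side has norm one and the right side has norm at most $1/2$. This contradiction shows that $\dim G\leq\dim V$.
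\end{proof}

\section{Examples.}

Our first example shows that the hypothesis on the cones is needed.

\begin{exa}\label{ex:factor}
Give $\R\times\R^{n-1}$ the constant cone field $[0,\infty)\times C'$, where $C'$ is proper. For every increasing homeomorphism $\varphi$ of $\R$, the map $(s,y)\mapsto(\varphi(s),y)$ is a causal automorphism. So the automorphism group is not locally compact, and Theorem \ref{thm:continuation} fails as well. For $n=2$ this is the Minkowski plane.
\end{exa}

The second is a Lorentzian variant of the example of Calabi and Hartman \cite{CH}, with boosts in place of rotations. It shows that the Lie groups of Corollary \ref{cor:spacetime} need not act by Lipschitz maps.

\begin{exa}\label{ex:boost}
Let $n\geq3$, and let $J$ generate the boosts of the $(x^0,x^1)$-plane. Choose a smooth function $\beta\geq0$ on $(0,\infty)$ with $r|\beta'(r)|\leq1/2$, equal to $\log\log(1/r)$ for small $r$ and to zero for $r\geq1$. Define
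\[
h(x)=e^{\beta(|x|)J}x,\qquad h(0)=0.
\]
Away from the origin, $Dh=e^{\beta J}(I+Jx\otimes d\beta)$ is invertible. The map $h$ is continuous at the origin, proper as a self-map of $\R^n\setminus\{0\}$, and the identity outside the unit ball. Hence it is a homeomorphism of $\R^n$ and a diffeomorphism off the origin.

The factor $e^{\beta J}$ is a Lorentz transformation, and $|Jx\otimes d\beta|\to0$ as $x\to0$. So the pull-back of the Minkowski metric by $h$ extends to a continuous Lorentzian metric $g$ on $\R^n$. Locally, a causal curve meets the origin in at most one interval of parameters. It follows that $h$ and $h^{-1}$ preserve causal curves, and $h$ also matches the two volume measures.

For a translation $T\neq\Id$, the map $h^{-1}Th$ is therefore a volume-preserving causal automorphism of $(\R^n,g)$. It is not Lipschitz at the origin, because $h^{-1}T$ is a diffeomorphism near that point, while $|h(x)|=|x|\log(1/|x|)$ for small $x$ on the expanding eigenline of $J$.
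\end{exa}

\end{document}
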